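\documentclass[12pt,a4paper,oneside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincor}[main]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{setup}[thm]{Set-Up}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cJ}{\mathcal{J}}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\stabirr}{stab.irr}
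\DeclareMathOperator{\uniirr}{uni.irr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\lct}{lct}

\begin{document}

\title{On Irrationality of Calabi--Yau and Fano Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a very general hypersurface $X\subset\PP^{n+1}$ of sufficiently large degree $d\geq n+1$ has degree of irrationality exactly $d-1$. This includes Calabi--Yau hypersurfaces and Fano hypersurfaces of index one, for which the known lower bounds were of order $\sqrt d$. The same method computes $\uniirr(X)$ for large $d\geq(1+\varepsilon)n$: it is $d-2$ if $d\leq 2n-1$, and $d-1$ otherwise.
\end{abstract}

\maketitle

\section{Introduction}

The \textit{degree of irrationality} of an irreducible complex projective variety $X$ of dimension $n$ is
\[ \irr(X):=\min\{\deg f \mid f:X\dashrightarrow\PP^n \text{ dominant}\}. \]
If $X\subset\PP^{n+1}$ is a smooth hypersurface of degree $d\geq2$, projection from a point of $X$ gives $\irr(X)\leq d-1$. Noether's theorem says that equality holds for plane curves. By \cite{BCD},\cite{BDELU}, it holds in every dimension if $X$ is very general and $d\geq 2n+1$. Yang \cite{Yang} obtained the same value, when $d\geq2n+2$, for two variants due to Bastianelli \cite{Bas}:
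\[ \stabirr(X):=\min_m\ \irr(X\times\PP^m),\qquad \uniirr(X):=\min_{X'\dashrightarrow X}\irr(X'). \]
Here $X'$ runs over the generically finite covers of $X$.

These results rest on traces of holomorphic $n$-forms, which force the fibres of a map of low degree to be collinear once $K_X$ is positive enough. As $d$ approaches $n$, traces give only $\irr(X)\geq d-n$. This is $2$ for a Calabi--Yau hypersurface and says nothing for a Fano hypersurface. Using Koll\'ar's reduction to characteristic $p$, Chen and Stapleton \cite{CS} found lower bounds in these cases, recently improved by Fiammengo \cite{Fi}. For $d=n+1$ and $d=n+2$ their bounds are of order $\sqrt d$. Our main result is that Noether's formula nevertheless persists.

\begin{main}\label{A}
There is an absolute constant $d_0$ with the following property. If $X\subset\PP^{n+1}$ is a very general hypersurface of degree $d\geq\max\{n+1,d_0\}$, then
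\[ \irr(X)=d-1. \]
\end{main}

For $d=n+1$ this is a high-dimensional counterpart of the fact, which follows from the work of Iskovskikh and Manin \cite{IM}, that a general quartic threefold has degree of irrationality $3$.

The method applies to correspondences as well. It shows that the range of Yang's formula for $\uniirr$ is nearly sharp, and it gives the value below that range.

\begin{main}\label{B}
Fix $\varepsilon>0$. Let $X\subset\PP^{n+1}$, $n\geq3$, be a very general hypersurface whose degree $d\geq(1+\varepsilon)n$ is sufficiently large in terms of $\varepsilon$. Then $\stabirr(X)=d-1$, whereas
\[ \uniirr(X)=\begin{cases} d-2&\text{if } d\leq 2n-1,\\ d-1&\text{if } d\geq 2n.\end{cases} \]
The last formula is unchanged if the covers $X'$ are allowed to map to any rationally connected variety in place of $\PP^n$.
\end{main}

The value $d-2$ comes from the tangent lines to $X$ along a rational curve. For surfaces this construction, and the corresponding theorem, are due to Lopez--Pirola \cite{LP} and Bastianelli \cite{Bas}. Chen, Lazarsfeld and Moretti \cite{CLM} showed that the rationally connected version of $\uniirr$ is the least gonality of a curve through $p\gg0$ general points. Hence we obtain

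\begin{maincor}
For $X$ as in Theorem \ref{B} and $p\gg0$, the $p$-connecting gonality of $X$ is $d-2$ if $d\leq2n-1$, and $d-1$ otherwise.
\end{maincor}

We have not computed $d_0$. We obtain no result for Fano hypersurfaces of index at least two, and no lower bound for $\stabirr$ or $\uniirr$ in the Fano case. A non-trivial lower bound for the latter would mean that $X$ is not unirational.

In place of holomorphic forms we differentiate with respect to the equation of $X$, as Clemens, Ein and Voisin do \cite{Cl},\cite{Ein},\cite{Vo}. Refinements of their method control rational curves down to $d\approx 3n/2$ \cite{CR},\cite{RY}. To go further, we regard a curve in $\PP^1\times X$ as an algebraic point of $X$ over $\CC(t)$, and we differentiate not only this point but also the equations of small height that it satisfies. This yields collinearity as soon as the genus of the curve is at least a fixed multiple of its degree. For curves coming from a map $X\dashrightarrow\PP^n$, that inequality is supplied by methods of birational rigidity \cite{Pu},\cite{dFEM},\cite{Zh}. As in \cite{BDELU} and \cite{Yang}, one must then study the residual intersection of the lines with $X$. We do so by a second height argument, over the function field of $X$.

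Section 2 sets up heights and variations. The collinearity theorem is proved in \S3 and the input from birational rigidity in \S4. Theorems \ref{A} and \ref{B} are deduced in \S5.

\section{Heights and variations}

Write $\PP=\PP^{n+1}$ with $n\geq3$, let $H$ be the hyperplane class, and put $S_j=H^0(\PP,\cO(j))$. Throughout, $X=\{G=0\}$, where the coefficients of $G\in S_d$ are algebraically independent over $\QQ$.

Let $T$ be a smooth projective curve with function field $F$. Degrees on a finite cover of $T$ are always divided by the degree of the cover, and $S_j$ also denotes the trivial bundle $S_j\otimes\cO_T$. We freely use three facts about bundles on $T$:
\begin{itemize}
\item a coherent quotient of $E$ of rank $r$ has degree at least $r\mu_{\min}(E)$;
\item $\mu_{\min}$ is additive in tensor products;
\item a subsheaf of a globally generated bundle $E$ has degree at most $\deg E$.
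\end{itemize}
In particular, a rank $r$ subsheaf of the pull-back of $T_{\PP^N}$ under a map of degree $b$ has degree at most $(r+1)b$.

For a closed subscheme $Y\subset\PP_F$, let $I_j(Y)\subset S_j$ be the subbundle of forms vanishing on $Y$, and put
\[ A_j(Y)=S_j/I_j(Y),\qquad r_j(Y)=\rk A_j(Y),\qquad D_j(Y)=\deg A_j(Y). \]
The slopes of $I_j(Y)$ lie between $-D_j(Y)$ and $0$. If $Y$ has pure dimension $k$, its \textit{height} is $h(Y)=H^{k+1}\cdot\overline Y\geq0$, where $\overline Y\subset\PP\times T$ is the closure. For a linear space, $h(Y)=D_1(Y)$ and $\mu_{\min}(I_j(Y))\geq-h(Y)$.

A form has height at most $b$ if its coefficients are sections of a line bundle of degree $b$. If such a form has degree $j$ and does not vanish on an integral $Y$, it cuts out a cycle of degree $j\deg Y$ and height at most $jh(Y)+b\deg Y$. We refer to this as B\'ezout's inequality.

If $Z$ is finite and reduced, then $A_j(Z)$ embeds, on a cover of $T$, in $\bigoplus_{z\in Z}z^*\cO(j)$. Thus $D_j(Z)\leq jh(Z)$. If all geometric points of $Z$ have height $\eta$, then also $D_j(Z)\leq j\eta\,r_j(Z)$.

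\begin{definition}
A quotient bundle $\cG$ of $S_j$ \textit{dominates} $Y$ if the kernel of $S_j\to\cG$ is contained in $I_j(Y)$.
\end{definition}

For a subsheaf $\cK\subset S_i$ with $i\leq j$, we write $\cG/\cK$ for the cokernel of $\cK\otimes S_{j-i}\to\cG$ modulo torsion. If $\cG$ dominates $Y$ and $\cK\subset I_i(Y)$, then $\cG/\cK$ dominates $Y$. If $\mu_{\min}(\cK)\geq-a$, then
\begin{equation}\label{mod}
\deg(\cG/\cK)\leq\deg\cG+a\,\bigl(\rk\cG-\rk(\cG/\cK)\bigr).
\end{equation}

\begin{lem}\label{points}
Let $z,z_1,\dots,z_k\in\PP(F)$ have height $\eta$, and let $a\geq0$.
\begin{enumerate}
\item Let $\cU$ be a coherent quotient of $\cK\otimes S_i$, where $\cK$ is a bundle with $\mu_{\min}(\cK)\geq-a$. If the image of $\cK\otimes I_i(z)$ has smaller rank than $\cU$, then $\deg\cU\geq i\eta-(a+\eta)\rk\cU$.
\item For $1\leq l\leq k$, let $\cK_l\subset S_m$ be a subsheaf with $\mu_{\min}(\cK_l)\geq-a$ which vanishes at $z_1,\dots,z_{l-1}$ but not at $z_l$. If $i\geq m$ and a quotient bundle $\cU$ of $S_i$ dominates all the $z_l$, then
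\[ \deg\cU\geq k(i-m)\eta-(a+\eta)\rk\cU. \]
\end{enumerate}
\end{lem}

\begin{proof}
In (1), $\cK\otimes I_i(z)$ has slopes at least $-a-\eta$. The cokernel of its map to $\cU$ is a quotient of $\cK\otimes z^*\cO(i)$ of positive rank. The inequality follows.

In (2), let $\cU_l\subset\cU$ be the sum of the images of $\cK_{l'}\otimes S_{i-m}$ for $l'\geq l$. Evaluation at $z_l$ kills $\cU_{l+1}$ but not $\cU_l$, so (1) applies to $\cU_l/\cU_{l+1}$. Add the resulting inequalities and use $\deg\cU\geq\deg\cU_1$.
\end{proof}

A reduced curve of degree $\nu$ spans a linear space of dimension less than $2\nu$, and inside that space it belongs to a bounded family. Hence such curves depend on $O_\nu(n)$ parameters, and their regularity and number of singular points are bounded in terms of $\nu$.

\begin{lem}\label{curves}
Let $Y\subset\PP_F$ be an integral curve of degree $\nu$ and height $h$.
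\begin{enumerate}
\item For $j\geq\nu$, one has $\binom{j-\nu+2}{2}h\leq D_j(Y)\leq j(j+1)h$.
\item Let $d$ be large in terms of $\nu$, and let $\cG$ be a quotient bundle of $A_d(Y)$, possibly on a cover of $T$. Then $(\rk\cG)^2h=O_\nu(\deg\cG+h)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) A general constant projection maps $\overline Y$ finitely and birationally onto a divisor of bidegree $(\nu,h)$ in $\PP^2\times T$. The bundle $A_j$ of the resulting plane curve has degree $\binom{j-\nu+2}{2}h$ and injects into $A_j(Y)$. For the upper bound, let $Z$ be the section of $Y$ by a general constant form of degree $j+1$. Then $A_j(Y)=A_j(Z)$ and $h(Z)\leq(j+1)h$.

(2) We may assume that $r=\rk\cG$ is large in terms of $\nu$. Put $j=\lfloor r/4\nu\rfloor$, so that $j\leq(d+1)/4$. Let $U\subset A_j(Y)$ be the maximal destabilizing subbundle. Since $r_j(Y)\leq\nu(j+1)$, part (1) gives $\mu(U)\geq c_\nu rh$ with $c_\nu>0$. As $Y$ is integral, the image of $U\otimes S_{d-j}$ in $A_d(Y)$ has corank at most $r_d(Y)-r_{d-j}(Y)=j\nu\leq r/4$. Its image in $\cG$ therefore has rank at least $3r/4$ and slopes at least $c_\nu rh$.
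\end{proof}

We now explain how the generality of $X$ is used. All objects in a given argument are defined over a finitely generated field $\Bbbk\subset\CC$. Complete the coefficients of $G$ to a transcendence basis of $\Bbbk$. For $Q\in S_d$, let $\partial_Q:\Bbbk\to\CC$ be the derivation with $\partial_QG=Q$ which kills the other basis elements. Base change along
\[ \Bbbk\to\CC[\epsilon]/(\epsilon^2),\qquad \alpha\mapsto\alpha+\epsilon\,\partial_Q\alpha, \]
deforms all our objects at once to first order.

In particular, let $\phi:V\to\Theta$ be a morphism of smooth varieties, with $\Theta$ defined over $\QQ$. We obtain a linear map, the \textit{variation} of $\phi$,
\begin{equation}\label{var}
S_d\longrightarrow H^0\bigl(V,\operatorname{coker}(T_V\to\phi^*T_\Theta)\bigr).
\end{equation}
At the generic point it sends $Q$ to the class of the tangent vector $\partial\phi$, for any extension $\partial$ of $\partial_Q$ to $\Bbbk(V)$. Over $F=\CC(t)$ we use the extension to $\overline{\Bbbk(t)}$ with $\partial_Qt=0$, and we define $\partial_Q$ for $Q\in S_d\otimes\overline F$ by linearity.

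Two properties will be used. Let $\phi,\phi'$ be field-valued points of varieties defined over $\QQ$.
\begin{itemize}
\item[(V1)] If $\partial G=Q$ and $\partial\phi=0$, then $Q$ vanishes on every subscheme of $X$ that is defined over $\QQ(\phi)$. Indeed, $\partial$ preserves the ideal of that subscheme.
\item[(V2)] The vectors $\partial\phi'$ for which $\partial\phi=0$ span a space of dimension at most the transcendence degree of $\QQ(\phi,\phi')$ over $\QQ(\phi)$.
\end{itemize}

\section{Correspondences}

In this section we study curves in $\PP^1\times X$ of degree less than $d$ over $\PP^1$.

\begin{definition}
A curve $\Gamma\to X$ is \textit{dense} if its image lies in an irreducible variety $\Sigma$ of dimension at least $2$ such that every form of degree at most $d$ vanishing on $\Gamma$ vanishes on $\Sigma$.
\end{definition}

The image of a dense curve has degree greater than $d$, since a curve of degree at most $d$ is cut out set-theoretically by cones of degree at most $d$. Its Hilbert function $p_\Gamma$ satisfies
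\begin{equation}\label{dense}
p_\Gamma(j)\geq \tfrac16\,j^2p_\Gamma(1)\qquad(1\leq j\leq d).
\end{equation}
To see this, choose an irreducible surface in $\Sigma$ with the same span. A general linear section of codimension two contains $p_\Gamma(1)-2$ independent points. Hence $p_\Gamma(j)\geq(p_\Gamma(1)-2)\binom{j+1}2$, and $p_\Gamma(1)\geq3$.

\begin{setup}\label{setup}
Fix $0<c<1$ and assume $n<d$. Let $\Gamma$ be the normalization of an irreducible curve in $\PP^1\times X$ whose projection $\pi:\Gamma\to\PP^1$ is finite of degree $\delta<d$. Let $L$ be the pull-back of $\cO_X(1)$, and put $e=\deg L$. We assume that $\Gamma$ is dense and that
\[ (n+2)\,h^0(\Gamma,L)\leq(1-c)\,de. \]
We regard the generic fibre of $\pi$ as a closed point $Z$ of $X$ over $F=\CC(t)$.
\end{setup}

\begin{thm}\label{collinear}
Fix $0<\gamma<1/2$. In Set-Up \ref{setup}, suppose that $d$ is sufficiently large in terms of $c$ and $\gamma$. Then $\delta\geq(1-\gamma)d$, and $Z$ lies on a line which is not contained in $X$.
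\end{thm}

In this section, implied constants depend only on $c$ unless indicated. The geometric points of $Z$ have height $\eta=e/\delta$. Let $m$ be the least positive integer with $r_m(Z)=\delta$, and put
\[ y=\delta/m,\qquad \Delta=g(\Gamma)+\delta-1. \]
Thus $\pi$ has $2\Delta$ ramification points, counted with multiplicity. For $j\geq m$ the subsheaf $A_j(Z)\subset\pi_*L^j$ has full rank, so
\begin{equation}\label{genus}
\Delta\leq je-D_j(Z)\qquad (j\geq m).
\end{equation}
In particular $\Delta\leq me$.

The next lemma is a consequence, of Olson type (cf.\ \cite{EL}), of the linear Kneser theorem of Hou, Leung and Xiang \cite{HLX}. That theorem concerns non-zero subspaces $A,B$ of a finite separable field extension. It states that $\dim AB\geq\dim A+\dim B-\dim E$, where $E$ is the subfield stabilizing $AB$.

\begin{lem}\label{kneser}
One has $r_j(Z)\leq2jy$ for all $j\geq1$.
\end{lem}

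\begin{proof}
We may assume $j<m$. Let $V\subset F(Z)$ be the $F$-span of $1$ and the affine coordinates of $Z$, so that $r_j(Z)=\dim V^j$. Put $B=V^j$.

Suppose that $A\neq0$ and $AB\neq F(Z)$, and let $E$ be the stabilizer of $AB$. Since $B$ contains $1$ and generates $F(Z)$, we have $\dim BE\geq2\dim E$. Applying the theorem to $A$ and $BE$ gives $\dim AB\geq\dim A+\frac12\dim B$. With $q=\lfloor(m-1)/j\rfloor$, it follows that
\[ \delta>\dim V^{qj}\geq\tfrac{q+1}2\dim B\geq\tfrac m{2j}\dim B.\qedhere \]
\end{proof}

The main step is the following substitute for the Cayley--Bacharach property.

\begin{prop}\label{CB}
There is $\theta=\theta(c)>0$ such that $m>\theta d$.
\end{prop}

\begin{proof}
We assume $m\leq\theta d$ and reach a contradiction when $\theta$ is small.

\smallskip\noindent\textit{Step 1: the variation of $Z$.}
Let $\cN$ be the normal sheaf of $\Gamma\to\PP^1\times\PP$. It contains $T_\PP|_\Gamma$ with colength $2\Delta$, so the Euler sequence gives $h^0(\cN)\leq(n+2)h^0(L)+3\Delta$. Let $\cG_0$ be the image of the variation $S_d\to\pi_*\cN$, modulo torsion. It dominates $Z$ by (V1), and $\deg\cG_0\leq h^0(\cN)$.

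The $\delta$-tuples of points of $\PP$ that impose $r_1(Z)$ conditions on linear forms depend on at most $2d\,r_1(Z)$ parameters. Using (V2), Lemma \ref{kneser} and $\Delta\leq\theta de$, we find
\begin{equation}\label{G0}
\deg\cG_0\leq(1-\tfrac{3c}4)de,\qquad \rk\cG_0\leq2d\,r_1(Z)\leq4dy.
\end{equation}

\smallskip\noindent\textit{Step 2: bundles of small degree dominating $Z$.}
Put $c_1=c^2/128$. We claim:
\begin{itemize}
\item[(a)] Let $i\geq(1-\frac c8)d$. If a quotient bundle $\cU$ of $S_i$ dominates $Z$ and $\deg\cU\leq(1-\frac c2)de$, then $\rk\cU\geq c_1dy$.
\item[(b)] Let $i\leq cd/8$, let $\cK$ be a direct summand of $I_i(Z)$, and put $s=\mu_{\max}(S_i/\cK)$. Let $\cG$ be a quotient bundle of $S_d$ dominating $Z$, with $\cG=\cG/\cK$ and $\deg\cG\leq(1-\frac c2)de$. Then $\cG$ has a subsheaf of rank at least $c_1dy$ with $\mu_{\min}\geq c_1ds/i$.
\end{itemize}

For (a), pass to a cover over which $Z$ splits, and put $a=8m\eta/c$. Suppose that $z_1,\dots,z_k\in Z$ have been chosen. Let $\cK_{k+1}$ be the part of the Harder--Narasimhan filtration of $I_m(\{z_1,\dots,z_k\})$ with slopes at least $-a$. Its corank in $S_m$ is at most $k+km\eta/a=(1+\frac c8)k$. As long as this is less than $\delta=r_m(Z)$, there is a point $z_{k+1}\in Z$ at which $\cK_{k+1}$ does not vanish. We can therefore continue until $k\geq(1-\frac c8)\delta$. Lemma \ref{points}(2) then gives
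\[ \deg\cU\geq(1-\tfrac{3c}8)de-\frac{16e}{cy}\rk\cU, \]
which proves (a).

For (b), if $s=0$ take $\cG$ itself. Otherwise let $u:\cO(s)\to S_i/\cK$ be a summand. The slopes of $I_i(Z)/\cK$ are not positive, so $u$ does not vanish on the closed point $Z$. Put $q=\lfloor cd/8i\rfloor$, and let $\cU$ be the image of
\[ u^q:\cO(qs)\otimes S_{d-qi}\to\cG. \]
Then $\mu_{\min}(\cU)\geq qs\geq c_1ds/i$. Moreover $\cU(-qs)$ is a quotient of $S_{d-qi}$ which dominates $Z$ and has degree at most $\deg\cG$. So (a) applies to it, and (b) follows.

By (a) and \eqref{G0}, we have
\begin{equation}\label{span}
p_\Gamma(1)\geq r_1(Z)\geq c_1y/2.
\end{equation}

\smallskip\noindent\textit{Step 3: equations of small height.}
Put
\[ B=2+16/c,\qquad J=\lceil36B/c_1\rceil+1,\qquad j=Jm,\qquad C=6B+9B^2J+4. \]
Thus $2m+1\leq j\leq J\theta d$, and $j/d$ is as small as we please. From now on $i$ denotes $1$ or $j$.

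Split $I_1(Z)$ and $I_j(Z)$ into line bundles, and arrange all the summands in one list $f_l:\cO(-b_l)\to S_{i_l}$ with $0\leq b_1\leq b_2\leq\cdots$. Let $A_i^N$ be the quotient of $S_i$ by the $f_l$ with $l\leq N$ and $i_l=i$. Put
\[ r_i^N=\rk A_i^N,\qquad s(N)=\max_{i\in\{1,j\}}\ \mu_{\max}(A_i^N)/i. \]
The function $s(N)$ is non-decreasing, since a line subbundle of positive degree survives in each further quotient. For a quotient bundle $\cG$ of $S_d$, let $\cG^N$ be its quotient by the multiples of $f_1,\dots,f_N$, modulo torsion.

Put $a_1=ce/(16y)$ and $a_2=a_1/C$. Let $N_1$ and $N_2$ be the numbers of indices with $b_l<a_1$ and $b_l<a_2$ respectively. At most $ie/a_1$ summands of $I_i(Z)$ have $b_l\geq a_1$. Together with Lemma \ref{kneser}, this gives $r_i^{N_1}\leq Biy$.

By \eqref{mod} and \eqref{G0}, $\deg\cG_0^{N_1}\leq(1-\frac c2)de$. The subsheaf provided by (b) has degree at most $de$, so
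\begin{equation}\label{first}
s(N_1)\leq \frac{e}{c_1^2\,dy}.
\end{equation}
Consequently
\begin{equation}\label{N2}
r_i^{N_2}\leq r_i^{N_1}+\frac{\deg A_i^{N_1}}{a_2}\leq Biy\,\bigl(1+O(i/d)\bigr)\leq2Biy.
\end{equation}

Let $N_0\leq N_2$ be the least $N\geq0$ such that $r_i^N\leq3Biy$ for both values of $i$. Suppose that $b_l=0$ for all $l\leq N_0$. Then these $f_l$ are constant forms vanishing on $\Gamma$, so $p_\Gamma(j)\leq3Bjy$. This contradicts \eqref{dense}, \eqref{span} and the choice of $J$. Hence $N_0\geq1$ and $b_{N_0}>0$.

\smallskip\noindent\textit{Step 4: the variation of the equations.}
For a geometric point $z$ of $Z$, let $T_z$ be the space of tangent vectors to $\PP$ at $z$ killed by $df_1,\dots,df_{N_0}$. These spaces are conjugate, of dimension $\tau$ say. As $j\geq2m+1$, forms of degree $j$ have arbitrary $1$-jets along $Z$. Therefore
\[ \tau\delta\leq r_j^{N_0}\leq3Bjy\leq\tfrac12c_1dy. \]
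Among $f_1,\dots,f_{N_0}$ there are at most $n+2$ linear forms. Together with at most $r_1^{N_0}\leq3By$ of the others, they already cut out the spaces $T_z$. Let $\Phi$ be the set of these indices. Since $\partial_Qf_l$ is a section of $S_{i_l}\otimes\cO(b_l)$, we obtain a map
\[ S_d\longrightarrow\mathcal P:=\bigoplus_{l\in\Phi}A^{N_0}_{i_l}\otimes\cO(b_l),\qquad Q\mapsto(\partial_Qf_l)_l. \]
Let $\cG_1$ be its image, and let $\cG$ be the image of $S_d$ in $\mathcal P\oplus\cG_0$. Then $\cG$ dominates $Z$.

If $Q\in S_d\otimes F$ maps to zero in $\cG_1$, then $\partial_Qf_l$ vanishes on $Z$ for $l\in\Phi$. Differentiating $f_l(z)=0$ shows that $\partial_Qz\in T_z$. So the kernel of $\cG\to\cG_1$ has rank at most $\tau\delta$, and the same holds for $\cG^N\to\cG_1^N$.

Put $w=Cdy$. Since $jy=J\delta\leq Jd$, we have
\[ \rk(\mathcal P\oplus\cG_0)\leq w,\qquad \deg\cG_1\leq\deg\mathcal P\leq w\,\bigl(b_{N_0}+j\,s(N_0)\bigr). \]
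Let $N_0\leq N\leq N_2$. By \eqref{mod}, \eqref{G0} and \eqref{first},
\[ \deg\cG^N\leq\deg\cG_0+\deg\mathcal P+wa_2\leq(1-\tfrac{3c}4+\tfrac c8)de+O(je)\leq(1-\tfrac c2)de. \]
Apply (b) to $\cG^N$ and project the resulting subsheaf to $\cG_1^N$. At least half of its rank survives, so
\begin{equation}\label{lower}
\deg\cG_1^N\geq\tfrac12c_1^2d^2y\,s(N).
\end{equation}

\smallskip\noindent\textit{Step 5: conclusion.}
Put $w_{N_0}=2w$, and $w_l=\rk\cG_1^{l-1}-\rk\cG_1^l$ for $N_0<l\leq N_2$. Then $\sum w_l\leq3w$. Repeated use of \eqref{mod} gives
\begin{equation}\label{upper}
\deg\cG_1^N\leq wj\,s(N)+\sum_{l=N_0}^Nw_lb_l.
\end{equation}
Now take $i=i_{N_0}$. Put $\chi_l=1$ if $i_l=i$, and $\chi_l=0$ otherwise. Then
\[ s(N)\geq\frac{\deg A_i^N}{i\,r_i^N}\geq\frac1{3Bi^2y}\sum_{l=N_0}^N\chi_lb_l. \]
We have $wj\leq\frac14c_1^2d^2y$ for small $\theta$. So \eqref{lower} and \eqref{upper} yield, for all $N_0\leq N\leq N_2$,
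\[ \sum_{l=N_0}^N(w_l-\kappa\chi_l)\,b_l\geq0,\qquad\text{where }\kappa=\frac{c_1^2d^2}{12Bi^2}. \]
The numbers $1/b_l$ are positive and non-increasing. Summation by parts therefore gives $\sum w_l\geq\kappa\sum\chi_l$, the sums running from $N_0$ to $N_2$. By the minimality of $N_0$ and \eqref{N2},
\[ \sum\chi_l=r_i^{N_0-1}-r_i^{N_2}>Biy. \]
Thus $3Cdy\geq c_1^2d^2y/(12i)$, that is, $i\geq c_1^2d/(36C)$. This contradicts $i\leq J\theta d$ for small $\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{collinear}]
By Proposition \ref{CB}, $\delta\geq m>\theta d$ and $y<1/\theta$.

We first find a curve of bounded degree through $Z$. Take $j=\lceil8/\theta\rceil$. By Lemma \ref{kneser}, $r_j(Z)<\binom{j+2}2$. Moreover the span of $Z$ has dimension $O(1)$ and height $O(\eta)$, and $I_j(Z)$ is spanned by forms of height $O(\eta)$. Start with the span. As long as one of these forms does not vanish on the current variety, cut by it and keep an $F$-irreducible component containing $Z$.

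After $O(1)$ steps we reach an integral $Y\supset Z$ with $r_j(Y)=r_j(Z)$, so $\dim Y\leq1$. By B\'ezout's inequality it has degree $\nu=O(1)$ and height $h=O(\eta)$. Since $\delta$ is large, $Y$ is a curve and is smooth along $Z$.

Choose $j_0=O(1)$, $j_0\geq\nu$, such that $I_{j_0}(Y)$ generates the ideal of $Y$ in all higher degrees. Let $\cG_Y$ be the image of the variation of the Hilbert point,
\[ S_d\to\mathcal Hom\bigl(I_{j_0}(Y),A_{j_0}(Y)\bigr). \]
It has rank $O(d)$ by (V2), and so degree $O(dh)$ by Lemma \ref{curves}(1).

Suppose $Y\subset X$. Then $\cG_Y$ dominates $Y$ by (V1), so $\cG_Y/I_{j_0}(Y)=A_d(Y)$. By \eqref{mod}, $D_d(Y)=O(dh)$, and Lemma \ref{curves}(1) forces $h=0$. Then $Y$ is a constant curve of bounded degree, contradicting the density of $\Gamma$. Hence $Y\not\subset X$, and B\'ezout's inequality gives $e\leq dh$. In particular $h$ and $\eta$ have the same order of magnitude.

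Next we bound $\Delta$ from below. Fix an integer $k$, take $d$ large in terms of $k$, and choose $k$ geometric points $z_1,\dots,z_k$ of $Z$. On a cover of $\PP^1$, let $\cG$ be the image of $S_d$ in the direct sum of $\cG_Y$ and the $k$ corresponding pull-backs of $\cN/\text{torsion}$. It dominates the $z_l$.

If $Q$ maps to zero in $\cG_Y$, then $\partial_Qz_l$ is tangent to $Y$. So the kernel of $\cG\to\cG_Y$ lies in a sum of $k$ line subbundles, each of degree at most $2\eta+2\Delta/\delta$. Thus $\cG'=\cG/I_{j_0}(Y)$ satisfies
\[ \deg\cG'\leq O(d\eta)+2k\Delta/\delta=O(kdh). \]
By Lemma \ref{curves}(2), $\rk\cG'=O(\sqrt{kd})$. Apply Lemma \ref{points}(2) to the subsheaves
\[ \cK_l=I_1(z_1)\cdots I_1(z_{l-1})S_{k-l+1}\subset S_k, \]
with $a=k\eta$. It gives $\deg\cG'\geq kd\eta-O_k(\sqrt d\,\eta)$. Choosing $k$ large in terms of $c$ and $\gamma$, we conclude that
\begin{equation}\label{Dlow}
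2\Delta\geq(1-\gamma^2/2)\,de.
\end{equation}

Finally we bound $\Delta$ from above. The points of $Z$ are equally distributed among the geometric components of $Y$. Hence $H^1(Y,\cO_Y(j')(-Z))=0$, and $j'\geq m$, for some $j'=\delta/\nu+O(1)$ with $j'\geq\delta/\nu$. For $j''=\lceil\delta/\nu\rceil-1$ we have $A_{j''}(Y)=A_{j''}(Z)$, and multiplication by a constant form embeds this bundle in $A_{j'}(Z)$. Put $u=\delta/(\nu d)$. From \eqref{genus}, Lemma \ref{curves}(1) and $dh\geq e$ we obtain
\[ 2\Delta\leq2j'e-2D_{j''}(Y)\leq(2u-u^2)\,de+O(e). \]
Comparison with \eqref{Dlow} gives $(1-u)^2\leq\gamma^2$. Since $\delta<d$ and $\gamma<1/2$, this means that $\nu=1$ and $\delta\geq(1-\gamma)d$.
\end{proof}

\section{Mobile systems}

The following proposition will provide the inequality required in Set-Up \ref{setup}.

\begin{prop}\label{mobile}
Let $n$ be sufficiently large and $d\geq n+1$, and let $f:X\dashrightarrow\PP^n$ be dominant. There is a resolution $\tilde f:\tilde X\to\PP^n$ of $f$ such that, with $M=\tilde f^*\cO(1)$, the class $K_{\tilde X}+2M-\frac1{20}H$ is $\QQ$-linearly equivalent to an effective divisor.
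\end{prop}

Besides Nadel vanishing and inversion of adjunction, we use the following results. An exposition is given in \cite{Ko}.
\begin{itemize}
\item[(R1)] (Pukhlikov \cite{Pu}.) On a smooth hypersurface of dimension greater than $2r$, an effective cycle of class $aH^r$ has multiplicity at most $a$ outside a closed set of dimension less than $r$.
\item[(R2)] (Corti, Pukhlikov \cite{Co},\cite{dFEM}.) Let $D_1,D_2$ be general members of a mobile system $\cM$ on a smooth variety $V$. The pair $(V,t\cM)$ is log canonical wherever $D_1\cdot D_2$ has multiplicity at most $4/t^2$. Along a non-canonical centre of codimension at least $3$, this multiplicity exceeds $4/t^2$.
\end{itemize}
We also borrow an idea of Zhuang \cite{Zh}: a multiplier ideal of small colength cannot be very singular. Let $\cJ$ be the multiplier ideal of $t\cM$, and let $v$ be a divisorial valuation with log discrepancy $A(v)$. Then $v(\cJ)\geq t\,v(\cM)-A(v)$. Hence, locally,
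\begin{equation}\label{zh}
\lct(\cJ)\geq\alpha\quad\Longrightarrow\quad\lct(\cM)\geq\frac{\alpha t}{1+\alpha}.
\end{equation}

\begin{lem}\label{alpha}
Let $V$ be a hypersurface of sufficiently large dimension with $K_V=0$, whose singularities are isolated double points of rank at least $3$. For every $D\in|kH|$, the pair $(V,D/8k)$ is log canonical.
\end{lem}

\begin{proof}
By (R1) on a smooth hyperplane section, $D$ has multiplicity at most $k$ outside a set of dimension at most one. Fix $p\in V$, and let $V'$ be a general hyperplane section through $p$. The multiplier ideal $\cJ$ of $\frac9{10k}D|_{V'}$ is cosupported on a finite set. By Nadel vanishing its colength is at most $h^0(V',2H)$. In large dimension this is less than the length of $\cO_{V',p}/\mathfrak m^4$. So $\cJ_p$ contains a function $\varphi\notin\mathfrak m^4$.

A general surface section through $p$ is smooth or has an $A_1$ point. On this surface, or on its smooth local double cover, $\varphi$ has order at most $6$. By inversion of adjunction, $\lct_p(\cJ)\geq1/6$. Now \eqref{zh} shows that $(V',D/8k)$ is log canonical at $p$, and inversion of adjunction gives the same for $V$.
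\end{proof}

\begin{proof}[Proof of Proposition \ref{mobile}]
Let $\cM\subset|kH|$ be the mobile system defining $f$. For classes on $\tilde X$ we write $D\geq D'$ if the difference is $\QQ$-linearly equivalent to an effective divisor. If $d\geq n+3$, then $K_{\tilde X}\geq H$ and there is nothing to prove.

Let $d=n+2$. The discrepancy of an exceptional divisor over $X$ is at least $1$, so it is at least half the log discrepancy. By Lemma \ref{alpha}, the pair $(X,\cM/16k)$ is therefore canonical. Thus $K_{\tilde X}+M/16k\geq H/16$.

Let $d=n+1$, and put $\lambda=21/20$. If $(X,\frac\lambda k\cM)$ is canonical, then $K_{\tilde X}+\frac\lambda kM\geq H/20$ and we are done. Otherwise let $\Sigma$ be a non-canonical centre.

We first show that $\Sigma$ has codimension two. If not, (R1) and (R2) give $\dim\Sigma\leq1$. Cut by a general hyperplane if $\Sigma$ is a curve, and then by a general hyperplane through a point of the centre. We get a smooth linear section $V$ of codimension at most two such that $(V,\frac\lambda k\cM)$ is not log canonical.

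Again by (R1) and (R2), $(X,\frac2k\cM)$ is log canonical outside a set of dimension at most one. So the multiplier ideal $\cJ$ of $\frac7{4k}\cM|_V$ is cosupported on a finite set. By Nadel vanishing its colength is at most $h^0(V,3H)=O(n^3)$.

On the other hand, an ideal of finite colength with $\lct<3$ in $N$ variables has colength at least $2^{\lfloor N/3\rfloor}$. Indeed, we may pass to a monomial initial ideal. There are then non-negative weights on the variables such that every monomial of the ideal has weight more than a third of their sum. So the ideal contains no square-free monomial in the $\lfloor N/3\rfloor$ lightest variables. Hence $\lct(\cJ)\geq3$, and \eqref{zh} gives $\lct(\cM|_V)\geq\frac{21}{16k}$. This is a contradiction.

Thus $\Sigma$ has codimension two, and the multiplicity $\mu$ of $\cM$ along it exceeds $k/\lambda$. Intersecting two members of $\cM$ gives $\deg\Sigma<\lambda^2d<2d$. By the Lefschetz theorem, $\deg\Sigma=d$. The intersection of $\Sigma$ with a very general $\PP^4$ is a curve of degree $d$ on a very general threefold of degree $d$. Its genus satisfies $2g-2\geq(d-8)d$ by \cite{Cl},\cite{Ein}; this also follows from Lemma \ref{points}(1) applied to its variation. By Castelnuovo's bound the curve is planar. So $\Sigma$ is a linear section of $X$.

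Let $X_1\subset X\times\PP^1$ be the blow-up of $\Sigma$, and let $V_t$ be the fibres of $X_1\to\PP^1$. Then $K_{X_1}=-V_t$. The $V_t$ are hyperplane sections of $X$, so they have isolated singularities. These are double points of rank at least $3$, because $X$ is general and quadratic forms of rank at most $2$ in $n$ variables have codimension greater than $n$. It follows that $X_1$ has only double points of rank at least $3$, along a set of dimension at most one. So it is Gorenstein and terminal.

The strict transform $\cM_1$ of $\cM$ is a mobile subsystem of $|k'H+\mu V_t|$, where $k'=k-\mu$. We have $k'\geq1$ because $M$ is big, and $\mu>20k'$. For each $t$, some member of $\cM_1$ does not contain $V_t$. By Lemma \ref{alpha} and inversion of adjunction, $(X_1,\cM_1/8k')$ is log canonical. As before, $(X_1,\cM_1/16k')$ is then canonical. On a resolution dominating $X_1$ we get
\[ K_{\tilde X}+\frac{M}{16k'}\geq-V_t+\frac{k'H+\mu V_t}{16k'}\geq\frac H{16}.\qedhere \]
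\end{proof}

\section{Proofs}

We begin with an observation on tangent lines. Write $T_pX\subset\PP$ for the tangent hyperplane at $p$.

\begin{lem}\label{tangent}
Let $d\geq3$.
\begin{enumerate}
\item There is no rational map $r:\PP\dashrightarrow X$ with $q\in T_{r(q)}X$ for general $q$.
\item There is no rational map $r:X\dashrightarrow X$ with image of dimension at most one such that $x\in T_{r(x)}X$ for general $x$.
\end{enumerate}
\end{lem}

\begin{proof}
The incidence variety $I=\{(q,p)\mid q\in T_pX\}\subset\PP\times X$ is a divisor of bidegree $(1,d-1)$ and a projective bundle over $X$. By the projective bundle formula, every $(n+1)$-cycle on $I$ has degree divisible by $d-1$ over $\PP$. This proves (1).

In (2), $r$ cannot be constant, so its image is a curve $D$. The pull-back of $I$ to $X\times\tilde D$, where $\tilde D$ is the normalization, is integral, because all hyperplane sections of $X$ are integral. It has degree $(d-1)\deg D>1$ over $X$, so it has no rational section.
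\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By \cite{BDELU} we may assume $d\leq2n$, so that $n$ is large. Suppose that $f:X\dashrightarrow\PP^n$ is dominant of degree $\delta\leq d-2$, and take $\tilde f$ as in Proposition \ref{mobile}.

Choose a smooth rational curve, of degree $N$ say, through at least $\dim S_d$ very general points of $\PP^n$. Let $\Gamma\subset\tilde X$ be the preimage of a very general translate. It is smooth by Kleiman's theorem and connected by the Fulton--Hansen theorem \cite{FL}. It is dense, since it passes through $\dim S_d$ very general points of $X$. By adjunction and Proposition \ref{mobile},
\[ 2g(\Gamma)-2=K_{\tilde X}\cdot\Gamma+\delta\bigl((n+1)N-2\bigr)\geq \tfrac1{20}e+\delta\bigl((n-1)N-2\bigr)\geq\tfrac1{20}e. \]
Riemann--Roch and Clifford's theorem give $h^0(L)\leq\frac{39}{40}e+1$. Since $e>d$, we are in Set-Up \ref{setup} with $c=1/50$.

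Apply Theorem \ref{collinear} with a small absolute constant $\gamma$, to be fixed below. We find that $\delta\geq(1-\gamma)d$. Moreover the fibre $Z$ of $f$ through the generic point $x$ of $X$ lies on a line $\ell\not\subset X$, defined over $\CC(X)$. Write
\[ \ell\cdot X=Z+R,\qquad 2\leq\rho:=\deg R\leq\gamma d. \]
The points of $Z$ are conjugate over $\CC(\PP^n)$ and $2\delta>d$, so $R$ is disjoint from $Z$. As $x$ varies, the lines $\ell$ sweep out an irreducible variety strictly containing $X$. So they fill $\PP$, and they form a family of dimension $n$.

\begin{claim}\label{small}
There is an absolute constant $h_0$ such that one of the following holds.
\begin{enumerate}
\item Every geometric point of $R$ sweeps out a variety of dimension at most one.
\item Every geometric point of $R$ sweeps out a variety of dimension at most $h_0$, and exactly one line of the family passes through a general point of $\PP$.
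\end{enumerate}
\end{claim}

The claim implies the theorem. Two distinct points of $R$ would determine $\ell$, which is impossible when $n>2h_0$. So $R=\rho\,r$ for a single point $r$, which is determined by $\ell$, and $\ell\subset T_rX$. This contradicts Lemma \ref{tangent}(2) in the first case and Lemma \ref{tangent}(1) in the second.
\end{proof}

\begin{proof}[Proof of Claim \ref{small}]
We compute heights of objects defined over $\CC(X)$ by restricting them to a general complete intersection curve $T\subset X$ and dividing all degrees by $H\cdot T$. The result does not depend on $T$. We take $T$ of large degree, so that the Harder--Narasimhan filtrations used below come from $X$ \cite{MR}. The point $x$ has height $1$. Since $\operatorname{Pic}X=\mathbf ZH$, the height of a linear space is an integer, which vanishes only if the space is constant.

Put $h=h(\ell)$. Every geometric point $r$ of $R$ spans $\ell$ together with $x$, so $h(r)\geq h-1$. Therefore
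\[ \rho(h-1)\leq h(R)\leq dh. \]

For a rational map $\phi:X\dashrightarrow\Theta$ to a product of flag varieties, let $\cG(\phi)$ be the quotient bundle of $S_d$ on $T$ given by the variation \eqref{var}. Up to torsion it is $\mathcal F/\operatorname{im}T_X$, where $\mathcal F\subset\phi^*T_\Theta$ is generically spanned by the vectors $\partial\phi$. Subsheaves of $T_X|_T\subset T_\PP|_T$ have degree at most $n+2$, so quotients of $T_X|_T$ have degree at least $-d$. Hence
\begin{equation}\label{F}
\deg\cG(\phi)\leq\deg\mathcal F+d.
\end{equation}
We record a zero-cycle by its Chow form. This is a point of a projective space with the same height as the cycle.

\smallskip\noindent\textit{Case 1: $h>h_0$.}
Take $\phi=((x,\ell),R)$. The tangent bundle of the variety of point-line flags is globally generated, of rank $2n+1$ and degree $(n+1)h+2$ on $T$. By (V2), the kernel of the projection from $\mathcal F$ to this bundle has rank at most $\rho$, and so degree at most $(\rho+1)h(R)$. As $T_X$ injects into $\mathcal F$, we have $\rk\cG(\phi)\leq d+\rho$.

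Put $b=-\mu_{\min}(I_1(\ell))\leq h$ and $\cG=\cG(\phi)/I_1(\ell)$. By \eqref{F} and \eqref{mod},
\[ \deg\cG\leq dh+(d+\rho)b+(\rho+1)h(R)+2d. \]
This is $O(\rho dh)$, so Lemma \ref{curves}(2) gives $\rk\cG=O(\sqrt\gamma\,d)$, with absolute constants.

By (V1), $\cG$ dominates the subscheme $R\subset\ell$. The equation of $R$ spans a line subbundle $\mathcal E\subset A_\rho(\ell)$ of degree $\rho h-h(R)$. The kernel of $A_d(\ell)\to A_d(R)$ is $\mathcal E\otimes A_{d-\rho}(\ell)$. It has slopes at least $-h(R)$, and
\[ D_d(R)=(d-\rho+1)h(R)+\tbinom\rho2h. \]
Hence $\deg\cG\geq(d-\rho-\rk\cG)\,h(R)$. Comparing the two bounds gives
\[ \bigl(1-O(\sqrt\gamma)\bigr)\,\rho\,(h-1)\leq h+b+2. \]
We now fix $\gamma$ small and the integer $h_0$ large, so that this forces
\[ \rho=2,\qquad h-b\leq(h-1)/100. \]
In particular $b>h/2$, so the last Harder--Narasimhan quotient of $I_1(\ell)$ has rank one. Its kernel defines a plane $\Pi\supset\ell$ of height $h-b$.

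Let $Z'$ be a closed point of $R$ over $\CC(X)$, with geometric points of height $\eta\geq h-1$. Choose a linear space $\Lambda$ over $\CC(X)$ of least dimension such that $Z'\subset\Lambda\subset\Pi$ and $h(\Lambda)\leq\eta/100$. It suffices to show that $\Lambda$ is constant. Indeed, $\Pi$ contains $x$ and so is not constant. Thus $\Lambda$ will be a fixed point or line, and (1) will hold.

Suppose then that $h(\Lambda)\geq1$. The maximal destabilizing subbundle $U\subset A_1(\Lambda)$ has slope at least $h(\Lambda)/3$. It does not vanish on $Z'$, since otherwise it would cut out a smaller linear space, of smaller height, containing $Z'$. Put
\[ \cG_1=\cG(\Lambda)/I_1(\Lambda),\qquad \cG_2=\cG(\Lambda,Z')/I_1(\Lambda). \]
The cycle $Z'$ has degree at most $2$. By (V2), its motions inside $\Lambda$ contribute a subsheaf of rank at most $4$ and degree at most $10\eta$. So the kernel of $\cG_2\to\cG_1$ has rank at most $4$, and $\rk\cG(\Lambda,Z')\leq4d$. By \eqref{F} and \eqref{mod},
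\[ \deg\cG_1\leq7d\,h(\Lambda),\qquad\deg\cG_2\leq7d\,h(\Lambda)+10\eta\leq d\eta/4. \]
Put $q=\lfloor d/2\rfloor$, and let $\cU$ be the image of $U^{\otimes q}\otimes S_{d-q}$ in $\cG_2$. Since $\cG_2$ dominates $Z'$, Lemma \ref{points}(1) applies with $a=0$ and gives $\rk\cU\geq d/4$. The image of $\cU$ in $\cG_1$ then has degree at least $(d/4-4)\,q\,h(\Lambda)/3$. For large $d$ this exceeds $7d\,h(\Lambda)$, a contradiction.

\smallskip\noindent\textit{Case 2: $h\leq h_0$.}
The direction of $\ell$ at $x$ is a section of $T_\PP(h-2)|_X$. It lifts to a vector $v$ of forms of degree $h-1$, so that $\ell$ is spanned by $x$ and $v(x)$. We have $v(p)\in\ell$ at the $\delta>h$ points $p$ of $Z$, and hence for all $p\in\ell$. Consequently a point $p$ with $p\wedge v(p)\neq0$ lies on at most one line of the family, namely the span of $p$ and $v(p)$. In particular, exactly one line passes through a general point of $\PP$.

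Let $r$ be a geometric point of $R$, sweeping out $\Sigma\subset X$. Suppose $r\wedge v(r)\neq0$. Then $r$ determines $\ell$, so $\Sigma=X$ and the fibre of $f$ through $r$ lies on $\ell$. Since $2\delta>d$, this fibre is $Z$, contradicting $R\cap Z=\emptyset$.

So $r$ is one of the finitely many zeros of $p\wedge v(p)$ on $\ell$. It follows that $\Sigma$ is defined over the algebraic closure of the field generated by the coefficients of $v$. This field has transcendence degree at most $(n+2)^{h_0}$. As $G$ vanishes on $\Sigma$ and has algebraically independent coefficients, $\Sigma$ imposes at most that many conditions on $S_d$. Therefore
\[ \binom{d+\dim\Sigma}{d}\leq(d+1)^{h_0}. \]
For large $d$ this gives $\dim\Sigma\leq h_0$, so (2) holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $W$ be a smooth projective rationally connected variety. Let $X'\subset W\times X$ be an irreducible subvariety which dominates $X$ and is generically finite of degree $\delta<d$ over $W$. Any variety which dominates $X$ and has degree less than $d$ over $W$ maps onto such a correspondence.

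Choose a rational curve through $\dim S_d$ very general points of $W$ \cite{KMM}. Every horizontal component of the pull-back of $X'$ passes through as many very general points of $X$, so it is dense. Since $h^0(L)\leq e+1$ and $d\geq(1+\varepsilon)n$, every dense curve satisfies the inequality of Set-Up \ref{setup} for some $c=c(\varepsilon)$. By Theorem \ref{collinear} with $\gamma=1/3$, each component has degree at least $2d/3$, so there is only one. Thus the general fibre $Z_w$ of $X'\to W$ lies on a line $\ell_w\not\subset X$. As before, these lines fill $\PP$.

The residual cycle $R_w=\ell_w\cdot X-Z_w$ has degree at most $d/3$. If one of its points swept out a variety of dimension at least two, the same construction would give a dense curve of degree at most $d/3$ over $\PP^1$. This contradicts Theorem \ref{collinear}. So each point of $R_w$ moves in dimension at most one. The lines form a family of dimension at least $n\geq3$, and therefore $R_w=(d-\delta)\,r(w)$ for a rational map $r:W\dashrightarrow X$.

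Suppose $\delta\leq d-2$, so that $\ell_w\subset T_{r(w)}X$. Then $r$ is not constant, and its image is a rational curve $D$. The Gauss map of $X$ is finite, so the second fundamental form is non-zero at a general point of $D$. The lines with contact order at least three at such points therefore sweep out a variety of dimension at most $n$. Hence $\delta=d-2$.

If $d\geq2n$, then $X$ contains no rational curve \cite{Vo}, so the least degree is $d-1$. If $d\leq2n-1$, then $X$ contains a line $D$. The tangent lines to $X$ at points of $D$ are parametrized by a $\PP^{n-1}$-bundle over $D$, which is rational. They fill $\PP$, and $X$ is not uniruled. So their residual intersections with $X$, of degree $d-2$, have a component dominating $X$. Hence the least degree is $d-2$.

Finally, suppose that $X\times\PP^m\dashrightarrow\PP^{n+m}$ is dominant of degree at most $d-2$. Apply the above with $W=\PP^{n+m}$ to the image of $X\times\PP^m$ in $W\times X$. Pulling $r$ back to $X\times\{t\}$ for general $t$ gives a map forbidden by Lemma \ref{tangent}(2). Thus $\stabirr(X)=d-1$.
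\end{proof}

\begin{thebibliography}{99}
\bibitem{Bas} F.~Bastianelli. On irrationality of surfaces in $\PP^3$. \textit{J. Algebra} 488 (2017).
\bibitem{BCD} F.~Bastianelli, R.~Cortini, and P.~De~Poi. The gonality theorem of Noether for hypersurfaces. \textit{J. Algebraic Geom.} 23 (2014).
\bibitem{BDELU} F.~Bastianelli, P.~De~Poi, L.~Ein, R.~Lazarsfeld, and B.~Ullery. Measures of irrationality for hypersurfaces of large degree. \textit{Compos. Math.} 153 (2017).
\bibitem{CLM} N.~Chen, R.~Lazarsfeld, and F.~Moretti. Connecting families of curves. arXiv:2609.20716.
\bibitem{CS} N.~Chen and D.~Stapleton. Fano hypersurfaces with arbitrarily large degrees of irrationality. \textit{Forum Math. Sigma} 8 (2020).
\bibitem{Cl} H.~Clemens. Curves on generic hypersurfaces. \textit{Ann. Sci. \'Ecole Norm. Sup.} 19 (1986).
\bibitem{CR} H.~Clemens and Z.~Ran. Twisted genus bounds for subvarieties of generic hypersurfaces. \textit{Amer. J. Math.} 126 (2004).
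\bibitem{Co} A.~Corti. Singularities of linear systems and 3-fold birational geometry. In \textit{Explicit birational geometry of 3-folds}, Cambridge Univ. Press, 2000.
\bibitem{dFEM} T.~de~Fernex, L.~Ein, and M.~Musta\c t\u a. Bounds for log canonical thresholds with applications to birational rigidity. \textit{Math. Res. Lett.} 10 (2003).
\bibitem{Ein} L.~Ein. Subvarieties of generic complete intersections. \textit{Invent. Math.} 94 (1988).
\bibitem{EL} S.~Eliahou and C.~Lecouvey. On linear versions of some addition theorems. arXiv:0802.3523.
\bibitem{Fi} E.~Fiammengo. Hypersurfaces that are far from ruled. arXiv:2611.22972.
\bibitem{FL} W.~Fulton and R.~Lazarsfeld. Connectivity and its applications in algebraic geometry. In \textit{Lecture Notes in Math.} 862, Springer, 1981.
\bibitem{HLX} X.~D.~Hou, K.~H.~Leung, and Q.~Xiang. A generalization of an addition theorem of Kneser. \textit{J. Number Theory} 97 (2002).
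\bibitem{IM} V.~A.~Iskovskikh and Yu.~I.~Manin. Three-dimensional quartics and counterexamples to the L\"uroth problem. \textit{Mat. Sb.} 86 (1971).
\bibitem{Ko} J.~Koll\'ar. The rigidity theorem of Fano--Segre--Iskovskikh--Manin--Pukhlikov--Corti--Cheltsov--de Fernex--Ein--Musta\c t\u a--Zhuang. In \textit{Birational geometry of hypersurfaces}, Springer, 2019.
\bibitem{KMM} J.~Koll\'ar, Y.~Miyaoka, and S.~Mori. Rationally connected varieties. \textit{J. Algebraic Geom.} 1 (1992).
\bibitem{LP} A.~F.~Lopez and G.~P.~Pirola. On the curves through a general point of a smooth surface in $\PP^3$. \textit{Math. Z.} 219 (1995).
\bibitem{MR} V.~B.~Mehta and A.~Ramanathan. Semistable sheaves on projective varieties and their restriction to curves. \textit{Math. Ann.} 258 (1982).
\bibitem{Pu} A.~V.~Pukhlikov. Birationally rigid Fano hypersurfaces. \textit{Izv. Math.} 66 (2002).
\bibitem{RY} E.~Riedl and D.~Yang. Rational curves on general type hypersurfaces. \textit{J. Differential Geom.} 116 (2020).
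\bibitem{Vo} C.~Voisin. On a conjecture of Clemens on rational curves on hypersurfaces. \textit{J. Differential Geom.} 44 (1996); correction, 49 (1998).
\bibitem{Yang} R.~Yang. On irrationality of hypersurfaces in $\PP^{n+1}$. arXiv:1803.07704.
\bibitem{Zh} Z.~Zhuang. Birational superrigidity and K-stability of Fano complete intersections of index 1. \textit{Duke Math. J.} 169 (2020).
\end{thebibliography}

\end{document}
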